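\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\let\pa=\partial
\let\na=\nabla
\let\Om=\Omega
\let\G=\Gamma
\let\eps=\epsilon
\let\vp=\varphi
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cV}{\mathcal V}
\newcommand{\bD}{\mathbb D}
\newcommand{\sm}{\mathsf m}
\newcommand{\sd}{\mathsf d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\rot}{rot}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\dist}{dist}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\ef}{\hfill$\blacksquare$\vskip 3mm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

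\begin{document}
\title{The inviscid limit for capillary-gravity waves with moving contact points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a two-dimensional free-surface flow in a vessel, with surface tension and with friction at the two contact points. We prove that every regular irrotational solution of the inviscid problem with acute contact angles is a vanishing viscosity limit of strong solutions of the Navier--Stokes problem with Navier slip. The amplitude is arbitrary, and for small viscosity $\nu$ the viscous solutions exist up to any time at which the inviscid one is still regular. The velocity, the free surface and the contact angles converge at the rate $\nu^{3/4}$. When the fluid starts from rest, the two problems have the same initial data.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the small viscosity limit of a free-surface flow in a corner domain. Let $I=(-1,1)$. The vessel $\cV\subset I\times\mathbb R$ is a simply connected open set with smooth boundary $\G_b$. It equals $I\times[0,\infty)$ in $\{z\ge0\}$, and it is bounded in $\{z<0\}$. At time $t$ the fluid fills
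\[
\Om_t=\{(x,z)\in\cV\,|\,z<\eta(t,x)\},\qquad \eta>0 .
\]
The free surface $\G_t=\{z=\eta(t,x)\}$ meets the vertical walls at two contact points. The contact angles $\omega_\pm(t)$, measured in the fluid, are given by
\[
\cos\omega_\pm=\pm\Psi(\eta_x(t,\pm1)),\qquad \Psi(k)=k(1+k^2)^{-1/2}.
\]

The contact points move according to the law of W. Ren and W. E \cite{RE}, in which a friction $\beta_c>0$ balances the Young stress $[\gamma]-\sigma\cos\omega_\pm$. For an ideal fluid this gives the water waves problem
\[
\mbox{(WW)}\qquad\left\{\begin{array}{ll}
\pa_tv+v\cdot\na v+\na P=-ge_2,\quad \dv v=0,\quad\curl v=0&\hbox{in }\Om_t,\\
P=\sigma\kappa,\quad \eta_t=v_2-v_1\eta_x&\hbox{on }\G_t,\\
v\cdot n_b=0&\hbox{on }\G_b,\\
\beta_c\eta_t=[\gamma]-\sigma\cos\omega_\pm&\hbox{at }x=\pm1,
\end{array}\right.
\]
where $\sigma>0$, $g\ge0$ and $\kappa=-\pa_x\Psi(\eta_x)$. For a fluid with viscosity $\nu>0$ and inverse slip length $\alpha\ge0$ it gives
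\[
\mbox{(NS)}\qquad\left\{\begin{array}{ll}
\pa_tv^\nu+v^\nu\cdot\na v^\nu+\na P^\nu-\nu\Delta v^\nu=-ge_2,\quad \dv v^\nu=0&\hbox{in }\Om^\nu_t,\\
(P^\nu-2\nu\,\bD v^\nu)n_t=\sigma\kappa^\nu n_t,\quad \eta^\nu_t=v^\nu_2-v^\nu_1\eta^\nu_x&\hbox{on }\G^\nu_t,\\
v^\nu\cdot n_b=0,\quad (2\,\bD v^\nu n_b+\alpha v^\nu)\cdot\tau_b=0&\hbox{on }\G_b,\\
\beta_c\eta^\nu_t=[\gamma]-\sigma\cos\omega^\nu_\pm&\hbox{at }x=\pm1,
\end{array}\right.
\]
where $\bD$ is the symmetric gradient. The law of \cite{RE} was obtained for viscous fluids. So the use of (WW) as a model rests on the expectation that it describes (NS) at high Reynolds number. Our purpose is to prove this.

\medskip
We first recall what is known when the boundary is smooth. N. Masmoudi and F. Rousset \cite{MR} proved the inviscid limit for a free surface without surface tension, by uniform estimates in conormal spaces. Surface tension was included by Y. Wang and Z. Xin \cite{WX} and by T. Elgindi and D. Lee \cite{EL}, and F. Wu \cite{FW} studied convergence rates. In a fixed domain with Navier slip, D. Iftimie and F. Sueur \cite{IS} showed that the boundary layer has width and amplitude $\sqrt\nu$. A fixed right-angled corner was considered by W. Guo and Y.-G. Wang \cite{GW}.

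For moving contact points, the two systems have been studied separately. M. Ming and C. Wang proved an a priori estimate for (WW) on a beach with angles below $\pi/6$ \cite{MW1}, which is the starting point of this paper. They then proved local well-posedness for angles below $\pi/16$ \cite{MW2}, and for all acute angles in a bounded domain \cite{MW3}. A compressible version is due to J. Huang, S. Li and C. Wang \cite{HLW}. On the viscous side, Y. Guo and I. Tice \cite{GT1,GT2} proved decay estimates near equilibrium for Stokes and Navier--Stokes flow, and solutions were constructed in \cite{ZT,GTWYZ}. See \cite{Ya} for droplets, \cite{GTY} for three dimensions, and \cite{GKLMS} for a Stokes wedge with fixed angle. In these viscous results $\nu$ is fixed. We know of no earlier result on the inviscid limit, or on a lifespan independent of $\nu$, with moving contact points.

\medskip
There are three difficulties. Firstly, the boundary values of the vorticity on the surface and on the wall do not match at a corner where the angle changes. One therefore cannot expect $v^\nu\in H^2$, and we take no spatial derivative of the equations. We differentiate once along the flow of the {\it inviscid} solution. The use of material derivatives at a corner comes from \cite{MW3}.

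Secondly, the error has size $\nu^{3/4}$, and at this size the nonlinear part of the curvature is exactly as strong as the viscous damping. We gain a small power of $\nu$ by linearizing the curvature at a smoothed slope which has the exact values at the contact points.

Thirdly, the convection of the boundary layer by itself is also critical. To control it one needs $\|v^\nu-v\|_{L^\infty}\le C\sqrt\nu$, with no logarithmic loss. We truncate this term, solve the truncated problem, and remove the truncation by a comparison principle for the vorticity. Maximum principles for the vorticity under slip conditions are classical in fixed domains \cite{Yu,CMR}. Here the boundary vorticity is not known to be bounded, and we argue by duality.

\medskip
To state the result, let $D_t=\pa_t+v\cdot\na$. A solution of (WW) on $[0,T]$ is called a {\it regular wave} if $\eta>0$, if $\omega_\pm(t)\in(0,\pi/2)$ on $[0,T]$, and if for some $p\in(2,3)$
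\begin{equation}\label{H}
\sup_{[0,T]}\Big(\|\eta\|_{C^3(\bar I)}+\|v\|_{W^{2,p}(\Om_t)}+\|D_tv\|_{W^{2,p}(\Om_t)}+\|D_t^2v\|_{H^1(\Om_t)}\Big)<\infty .
\end{equation}
Strong solutions of (NS) are defined in Section 3.

\begin{theorem}\label{main}
Let $(\eta,v)$ be a regular wave on $[0,T]$. Fix $t_0\in(0,T)$; if $v(0)=0$, one may also take $t_0=0$. There are $\nu_0,C>0$ such that, for every $\nu\in(0,\nu_0]$, system {\rm(NS)} has a strong solution $(\eta^\nu,v^\nu)$ on $[t_0,T]$ which satisfies, for all $t\in[t_0,T]$,
\begin{gather*}
\|\eta^\nu-\eta\|_{W^{2-1/p,p}(I)}+|\omega^\nu_\pm-\omega_\pm|+\|v^\nu-v\|_{L^2(\Om^\nu_t\cap\Om_t)}\le C\nu^{3/4},\\
\|v^\nu-v\|_{L^\infty(\Om^\nu_t\cap\Om_t)}\le C\nu^{1/2},\qquad \|\curl v^\nu\|_{L^2(\Om_t^\nu)}\le C\nu^{1/4}.
\end{gather*}
If $t_0=0$, then $\eta^\nu(0)=\eta(0)$ and $v^\nu(0)=0$.
\end{theorem}

\begin{rmk}
The inviscid solution is an input of the theorem. No smallness is asked of it, of $T$, or of the angles. The basic energy of \cite{MW3} controls
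\[
\|v\|_{H^2}+\|\na v\|_{L^\infty}+\|D_tv\|_{H^{3/2}}+\|D_t^2v\|_{L^2}+\|\kappa\|_{H^2},
\]
and the local theory there also uses a second energy with one more material derivative. Lemma \ref{suff} shows that one more material derivative is all that \eqref{H} needs.
\end{rmk}

\begin{rmk}
A moving irrotational flow does not in general satisfy the viscous boundary conditions. The interval $[0,t_0]$ is used only to prepare compatible viscous data. No preparation is needed when the fluid is released from rest.
\end{rmk}

\begin{rmk}
The three rates for the velocity are those of a layer of width and amplitude $\sqrt\nu$. We do not claim that the rate for the surface is optimal. Uniqueness for {\rm(NS)} is obtained only within the set $\cB$ of Section 6. Non-acute angles and three dimensions are not treated.
\end{rmk}

\noindent{\bf Organization of this paper.} Notations are listed in Section 2, and the variation formulation is given in Section 3. Section 4 collects elliptic estimates and trace results. In Section 5 we write the equation for the difference of the two solutions. Section 6 solves a truncated version of this equation, uniformly in $\nu$. In Section 7 we estimate the vorticity, remove the truncation and finish the proof.

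\section{Notations}

\noindent- $\Om=\Om_0$, $\G=\G_0$ and $\Sigma=\pa\Om\cap\G_b$. Functions on $\G$ are viewed as functions of the horizontal coordinate $s\in I$.\\
- $n_t,n_b$ (or simply $n$) are unit outward normals, and $\tau_t,\tau_b$ are unit tangents.\\
- A dot is the time derivative at a fixed point of $\Om$. $\|\cdot\|$ is the norm of $L^2(\Om)$.\\
- $\rot f=(\pa_2f,-\pa_1f)$ and $\curl w=\pa_1w_2-\pa_2w_1$.\\
- $w^\perp=w\cdot(-\eta_x(0,s),1)$ on $\G$. Note that $(\rot f)^\perp=-\pa_s(f|_\G)$.\\
- $V=\{w\in H^1(\Om)^2\,|\,\dv w=0,\ w\cdot n_b=0\hbox{ on }\Sigma\}$, and $H$ is its closure in $L^2$.\\
- $V_1=\{w\in V\,|\,w^\perp\in H^1(I)\}$.\\
- $|k|_c=|k(1)|+|k(-1)|$ for a function $k$ on $\bar I$.\\
- $p'$ is the conjugate exponent of $p$, and $\frac1q=\frac12(\frac12+\frac1p)$. Thus $2<q<p$.\\
- $Z=W^{1-1/p,p}(I)$ and $Z_0=H^{1/2+\varkappa}(I)$. Here $\varkappa>0$ is fixed so that $Z\subset H^{1/2+2\varkappa}(I)$. Also $H^1(I)\subset Z$.\\
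- $\tilde H^{1/2}$ is the space of $k\in H^{1/2}(I)$ with $\int_I|k|^2(1-s^2)^{-1}ds<\infty$. Its dual is $H^{-1/2}(I)$. The dual of $H^{1/2}(I)$ is written $(H^{1/2})'$.\\
- $\eps=\nu^{3/4}$.\\
- Three parameters $\Lambda,\lambda,R\ge1$, independent of $\nu$, are fixed in the proof. Constants $C,c,C_0,C_1,\dots$ depend only on the wave, the vessel, the physical constants and $t_0$. Constants $C_*$ may also depend on $\Lambda,\lambda,R$.\\
- $o(1)$ is a quantity bounded by $C_*\nu^c$. We always take $\nu$ small, depending on $\Lambda,\lambda,R$.\\
- $\|f\|_{L^r_\lambda}=\|e^{-\lambda t}f\|_{L^r(0,T)}$.

\section{Variation formulation and the inviscid flow}

Let $\psi\in H^1(\Om^\nu_t)^2$ be divergence free and tangent to $\G_b$. Assume that its flux $\phi=\psi\cdot(-\eta^\nu_x,1)$ through $\G^\nu_t$ belongs to $H^1(I)$. Multiplying (NS) by $\psi$ and integrating by parts, in $\Om^\nu_t$ and then in $I$, one finds
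\begin{equation}\label{weak}
\begin{split}
&\int_{\Om^\nu_t}(\pa_tv^\nu+v^\nu\cdot\na v^\nu)\cdot\psi+2\nu\int_{\Om^\nu_t}\bD v^\nu:\bD\psi+\nu\alpha\int_{\G_b\cap\pa\Om^\nu_t}v^\nu\cdot\psi\\
&\qquad+\int_I\big(\sigma\Psi(\eta^\nu_x)\phi_x+g\eta^\nu\phi\big)dx+\sum_\pm\big(\beta_c\eta^\nu_t-[\gamma]\big)\phi\big|_{x=\pm1}=0 .
\end{split}
\end{equation}
This identity contains the momentum equation, both stress conditions and the contact law. A regular wave satisfies it with $\nu=0$.

A {\it strong solution} of (NS) is a pair $(\eta^\nu,v^\nu)$ with the following properties. The quantities
\[
\|\eta^\nu\|_{W^{2-1/p,p}(I)},\qquad\|v^\nu\|_{W^{1,p}(\Om^\nu_t)},\qquad\|\pa_tv^\nu+v^\nu\cdot\na v^\nu\|_{L^2(\Om^\nu_t)}
\]
are essentially bounded in time. The field $v^\nu$ is divergence free and tangent to $\G_b$, the kinematic condition holds, and \eqref{weak} holds for almost every $t$. In this class $\eta^\nu_x$ and $\eta^\nu_t$ are continuous in $x$, so the angles and the speeds of the contact points are defined pointwise.

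Let $X=(x,z):[0,T]\times\Om\to\mathbb R^2$ be the flow of $v$. Then $\det\na X=1$, $\dot X=v\circ X$, and \eqref{H} gives
\begin{equation}\label{X}
X\in W^{2,\infty}(0,T;W^{2,p}(\Om))\cap W^{3,\infty}(0,T;H^1(\Om)).
\end{equation}
On $\G$ we have $x_s\ge c$ and $x_s,z_s\in W^{2,\infty}(0,T;Z)$. On $\Sigma$, near the two corners, $x=\pm1$ for all $t$.

\section{Elliptic estimates and traces in the corner domain}

We use the following facts from \cite[Chapters 3--5]{Gr}. Since the angles are acute, the first singular exponent $\pi/\omega_\pm$ is larger than $2$. Hence, for $r\in[p',p]$,
\begin{equation}\label{Dir}
\Delta:\ W^{2,r}(\Om_t)\cap W^{1,r}_0(\Om_t)\to L^r(\Om_t)\quad\hbox{is an isomorphism.}
\end{equation}
After pulling back by $X$, the operator depends continuously on $t$, so the bounds are uniform on $[0,T]$. Likewise, harmonic functions with Neumann data in $W^{1-1/r,r}$ on each side belong to $W^{2,r}$.

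The trace $w\mapsto w^\perp$ maps $H$ to $(H^{1/2})'$, and $H\cap W^{1,r}$ to $W^{1-1/r,r}(I)$. Its values have mean zero. For $\phi$ with mean zero, let $\cL\phi$ be the harmonic gradient in $H$ with $(\cL\phi)^\perp=\phi$. Then $\cL$ is a bounded right inverse of the trace in all these spaces.

We fix an extension operator from $I$ to $\mathbb R$, built by higher order reflection. It is bounded on $H^a(I)$ for $|a|\le2$, on $Z$, and on $W^{2-1/p,p}(I)$. Extending, mollifying at the scale $\eta(0,s)$ minus the height, and cutting off, we get an operator $E$ with $(E\zeta)|_\G=\zeta$ and
\[
E:\ (H^{1/2})'\to L^2(\Om),\qquad H^a(I)\to H^{a+1/2}(\Om)\ \ (\tfrac12\le a\le\tfrac32),\qquad W^{2-1/p,p}(I)\to W^{2,p}(\Om).
\]
In particular $E$ maps $H^1(I)$ into $W^{1,4}(\Om)\subset L^\infty(\Om)$. The cut-off is supported so close to $\G$ that $X(t,\cdot)$ maps its support into $\{z>0\}$ for all $t$.

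For $r>2$ the space $W^{1,r}(\Om)$ is an algebra, and it multiplies $H^1$ and $W^{1,r'}$. The spaces $Z$ and $Z_0$ are algebras of H\"older functions. They multiply $H^{1/2}(I)$, $\tilde H^{1/2}$ and their duals.

\begin{lemma}\label{oneD}
{\rm(i)} If $k_0\in Z_0$ and $|k_0|_c=0$, then $\|k_0k\|_{\tilde H^{1/2}}\le C\|k_0\|_{Z_0}\|k\|_{H^{1/2}}$.

\noindent{\rm(ii)} For $\phi\in H^1(I)$,
\[
\Big|\int_Ik\phi_s\Big|\le C\|k\|_{\tilde H^{1/2}}\|\phi\|_{H^{1/2}},\qquad\Big|\int_Ik\phi_s\Big|\le C\|k\|_Z\big(\|\phi\|_{H^{1/2}}+|\phi|_c\big).
\]
{\rm(iii)} For $k\in L^2(I)$, let $M$ be the least constant such that $|\int_Ik\phi_s|\le M\|\phi\|_{W^{1-1/p',p'}}$ for all $\phi\in C_c^\infty(I)$ with mean zero. Then $M+\|k\|_{L^2}$ is equivalent to $\|k\|_Z$.

\noindent{\rm(iv)} There is a linear operator $\Pi$ such that $|k-\Pi k|_c=0$ and
\[
\|\Pi k\|_Z\le C\|k\|_Z,\quad\|k-\Pi k\|_{Z_0}\le C\nu^{\varkappa/8}\|k\|_Z,\quad\|\Pi k\|_Z\le C\nu^{-1/8}\big(\|k\|_{L^2}+|k|_c\big).
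\]
\end{lemma}

\pf In (i) one has $|k_0|\le C\|k_0\|_{Z_0}(1-s^2)^\varkappa$, while $k\in L^r$ for all $r<\infty$. This bounds the weighted integral. The first part of (ii) says that $\pa_s$ maps $H^{1/2}(I)$ to $H^{-1/2}(I)$. For the second part, write $k$ as an affine function plus an element of $\tilde H^{1/2}$. Part (iii) says that $k\in Z$ if and only if $k_s\in W^{-1/p,p}(I)$; the mean-zero condition removes only one dimension. For (iv), extend $k$, mollify at scale $\nu^{1/8}$, and add the affine function that restores the two end values. \ef

For two vector fields on a plane domain we set
\[
\cN(U,\psi)=\int dU_2\wedge d\psi_1-dU_1\wedge d\psi_2 .
\]
This form is invariant under changes of variables that preserve orientation. For divergence-free fields in $H^1$, expanding the products gives
\begin{equation}\label{curlid}
2\int\bD U:\bD\psi=\int\curl U\,\curl\psi+2\cN(U,\psi).
\end{equation}
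If $U$ is $C^1$, Stokes' formula gives
\begin{equation}\label{N1}
\cN(U,\psi)=\oint\psi_2\,dU_1-\psi_1\,dU_2 .
\end{equation}
If $U,\psi\in H^1(\Om_t)^2$ are both tangent to $\pa\Om_t$, then
\begin{equation}\label{N2}
\cN(U,\psi)=-\int_{\pa\Om_t}\kappa\,U\cdot\psi,
\end{equation}
where $\kappa\in L^\infty$ is the curvature of the two sides. This follows from \eqref{N1} for smooth fields vanishing near the corners. Such fields are dense among tangent fields, by Hardy's inequality.

\begin{lemma}\label{slip}
Let $U\in H^1(\Om_t)^2$ be divergence free and tangent to $\pa\Om_t$. Suppose that $|\int\bD U:\bD\psi|\le M\|\psi\|_{W^{1,p'}}$ for all fields $\psi$ of the same kind. Then $\|U\|_{W^{1,p}}\le C(M+\|U\|_{H^1})$.
\end{lemma}

\pf Write $U=\rot\theta_0$ and $\psi=\rot\theta$ with $\theta_0,\theta\in H^2\cap H^1_0$. By \eqref{curlid}, \eqref{N2} and \eqref{Dir},
\[
\Big|\int\Delta\theta_0\,\Delta\theta\Big|\le C(M+\|U\|_{H^1})\|\Delta\theta\|_{L^{p'}} .
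\]
Since $\Delta\theta$ is an arbitrary $L^2$ function, $\Delta\theta_0\in L^p$. Now apply \eqref{Dir} again. \ef

Let $d_1=\eta(t,x)-z$. Let $d_2$ be a smooth function on $\bar\cV$ with bounded derivatives, equal to the distance to $\G_b$ near $\G_b$, and bounded below away from $\G_b$. In $\Om_t$, the function $\min(d_1,d_2)$ is comparable to $\dist(\cdot,\pa\Om_t)$. Since $v$ is Lipschitz, the kinematic and wall conditions give
\begin{equation}\label{dist}
|D_td_i|\le Cd_i\qquad\hbox{in }\Om_t,\quad i=1,2 .
\end{equation}

\begin{lemma}\label{layer}
Let $\theta\in H^1_0(\Om_t)$ satisfy $|\Delta\theta|\le e^{-\dist(\cdot,\pa\Om_t)/\ell}$, with $\ell$ small. Then $\|\na\theta\|_{L^\infty}\le C\ell$.
\end{lemma}

\pf Multiplying $\ell$ by a constant, we may assume $|\Delta\theta|\le\sum_ie^{-d_i/\ell}$. We have
\[
-\Delta\big(\ell^2(1-e^{-d_i/\ell})\big)=(|\na d_i|^2-\ell\Delta d_i)e^{-d_i/\ell}\ge\tfrac12e^{-d_i/\ell}-C\ell^2 .
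\]
Add these two functions and $\ell^2$ times a positive concave quadratic polynomial. The maximum principle then gives $|\theta|\le C\ell^2$.

Let $L=\|\na\theta\|_{L^\infty}$, which is finite by \eqref{Dir}. Let $\chi$ be a cut-off at scale $\ell$ around an arbitrary point. By \eqref{Dir}, $\|\chi\theta\|_{W^{2,p}}\le C\ell^{2/p}(1+L/\ell)$. Interpolate between $C^0$ and $C^{2-2/p}$, with $a=(2-2/p)^{-1}<1$:
\[
L\le C\big(\ell^{2/p}(1+L/\ell)\big)^a\,\ell^{2(1-a)}=C\ell\,(1+L/\ell)^a .
\]
Hence $L\le C\ell$. \ef

The last lemma of this section explains hypothesis \eqref{H}. It is not used later.

\begin{lemma}\label{suff}
A solution of {\rm(WW)} with $\eta>0$ and acute angles is a regular wave if
\[
\sup_{[0,T]}\big(\|\eta\|_{H^4}+\|v\|_{H^2}+\|\na v\|_{L^\infty}+\|D_tv\|_{H^{3/2}}+\|D_t^2v\|_{H^1}+\|D_t^3v\|_{L^2}\big)<\infty .
\]
\end{lemma}

\pf By \cite[Section 2]{MW3}, for small $a>0$, the Neumann problem in $\Om_t$ with source in $H^{1+a}$ and data in $H^{3/2+a}$ on each side has its solution in $H^{3+a}$. On $\G_t$, let a prime be the arclength derivative, let $\chi$ be the angle of the tangent, and put $\varsigma=v'\cdot\tau_t$. Then
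\[
\sigma\chi'=-P,\quad D_t\chi=v'\cdot n_t,\quad D_t^2\chi=(D_tv)'\cdot n_t-2\varsigma D_t\chi,\quad(D_tf)'=D_t(f')+\varsigma f' .
\]
The hypothesis gives $\varsigma,D_t\chi\in H^{1/2}\cap L^\infty$ and $D_t\varsigma,D_t^2\chi\in L^2$. Euler's equation gives $\na D_tP,\na D_t^2P\in L^2$. So $D_t(\chi')$ and $D_t^2(\chi')$ are bounded in $H^{1/2}$ modulo constants. Commuting, we obtain $D_t\chi\in H^{3/2}$, and then $D_t^2\chi\in H^1$.

The first fact gives $v\cdot n_t\in H^{5/2}$, and so $v\in H^{2+a}$. The second then gives $D_tv\cdot n_t\in H^{3/2+a}$. Moreover $D_tv\cdot n_b=-v\cdot\na_vn_b\in H^{3/2+a}$ on the wall, and $\Delta P=-{\rm tr}(\na v)^2\in H^{1+a}$. Hence $D_tv\in H^{2+a}$. Finally $H^{2+a}\subset W^{2,p}$ for $p$ close to $2$. \ef

\section{New formulation for the difference}

\subsection{The unknowns}

A {\it state} is a pair $u=(h,w)$, where $h\in H^1(I)$ has mean zero and $w\in V_1$. We look for trajectories with $\dot h=w^\perp$. Define the time-dependent linear operators
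\begin{gather*}
Qh=h-\frac12\int_Ix_sh\,ds,\qquad Q_1h=x_sQh,\\
\cT w=w+\cL(Q_1-1)w^\perp,\qquad\cK h=\cL\dot Q_1h+(EQh)\rot\dot x .
\end{gather*}
Since $\int_Ix_s=2$, the operator $Q_1$ is an isomorphism of functions with mean zero. Hence $\cT$ is invertible, and $(\cT w)^\perp=Q_1w^\perp$. By \eqref{X}, the following operators are bounded uniformly in $t$:
\begin{equation}\label{ops}
\begin{array}{l}
\cT,\ \cT^{-1},\ \dot\cT,\ \ddot\cT\quad\hbox{on }H\hbox{ and on }H\cap W^{1,r},\ r\in[p',p];\\[1mm]
\cK,\ \dot\cK:\ H^1(I)\to W^{1,p}\ \hbox{ and }\ (H^{1/2})'\to L^2;\qquad\ddot\cK:\ H^1(I)\to L^2 .
\end{array}
\end{equation}
For the last bound, note that $\dddot x\in H^1(\Om)$ vanishes on $\Sigma$ near the corners. Its trace on $\G$ is therefore in $\tilde H^{1/2}$, and $\dddot x_s\in(H^{1/2})'$.

To a state we associate
\begin{gather*}
\zeta=Qh,\quad\zeta_1=Qw^\perp+\dot Qh,\quad\xi=E\zeta,\quad\xi_1=E\zeta_1,\\
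\Phi=X+\xi e_2,\quad J=\det\na\Phi,\quad B=J^{-1}\na\Phi,\quad B_0=\na X,\\
Y=\cT w+\cK h,\quad Y_1=\dot\cT w+\dot\cK h+\cK w^\perp,\quad b=Y+\xi_1\rot x .
\end{gather*}
Along a trajectory, $\dot\zeta=\zeta_1$, $\dot\xi=\xi_1$ and $\dot Y=\cT\dot w+Y_1$. The viscous solution will be given by
\begin{equation}\label{ansatz}
\eta^\nu(t,x(t,s))=z(t,s)+\zeta(t,s),\qquad v^\nu\circ\Phi=U:=\dot X+BY .
\end{equation}
When $\xi$ is small in $W^{2,p}$, the map $\Phi$ is a $C^1$ diffeomorphism from $\Om$ onto $\Om^\nu_t$.

The term $\xi\rot\dot x$ in $Y$ removes $\na\xi$ from the linear part of $U$, as in the good unknown of Alinhac \cite{Al} (see also \cite{MR}). The matrix $B$ is the Piola transform, which is used for contact points in \cite{GT1,GT2}.

\begin{lemma}\label{kin}
If $\dot h=w^\perp$, then $v^\nu$ is divergence free and tangent to $\G_b$, and the kinematic condition holds. Moreover
\begin{equation}\label{bid}
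U=\dot\Phi+Bb,\qquad\dot J+\dv b=0,\qquad b\cdot n=0\ \hbox{ on }\pa\Om .
\end{equation}
\end{lemma}

\pf For a vector $W$ one has $\adj(\na\Phi)W=W_1\rot\Phi_2-W_2\rot\Phi_1$. Put $\tilde w=\cT w+\cL\dot Q_1h\in V$. Then
\[
\adj(\na\Phi)U=\adj(\na X)\dot X+\rot(\dot x\xi)+\tilde w .
\]
Each term is divergence free, and so $\dv v^\nu=0$. Since $\adj(\na\Phi)e_2=-\rot x$, we get $U-\dot\Phi=Bb$.

Next, $b=\tilde w+\pa_t(\xi\rot x)$ and $J=1-\na\xi\cdot\rot x$. This gives the second identity. On $\G$ we have $\tilde w^\perp=\pa_t(x_s\zeta)$ and $(\xi\rot x)^\perp=-x_s\zeta$, so $b^\perp=0$. On $\Sigma$, the function $x$ is constant wherever $\xi\ne0$, so $b\cdot n_b=0$. Thus $U-\dot\Phi$ is tangent to $\pa\Om^\nu_t$. This is the kinematic condition on $\G^\nu_t$ and the tangency condition on $\G_b$. \ef

\subsection{The equation}

The test fields in \eqref{weak} are exactly those given by $\psi\circ\Phi=\tilde\vp:=B\cT\vp$ with $\vp\in V_1$. The flux of $\psi$ at the point $x(t,s)$ is $Q\vp^\perp(s)$. We introduce
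\begin{gather*}
\cD_\Phi(U,\psi)=2\int_\Om J\sym\big(\na U(\na\Phi)^{-1}\big):\sym\big(\na\psi(\na\Phi)^{-1}\big)+\alpha\int_\Sigma U\cdot\psi\,|\na\Phi\,\tau_b|,\\
\sd(w,\vp)=\cD_X(B_0\cT w,B_0\cT\vp),\qquad\sm(w,\vp)=\int_\Om J\,B\cT w\cdot B\cT\vp,\\
S(k)=\sigma\Psi\Big(\frac{z_s+k}{x_s}\Big)-\sigma\Psi\Big(\frac{z_s}{x_s}\Big),\qquad A=S'(\Pi h_s),\qquad\langle k\rangle(\vp)=\int_Ik\,\vp^\perp_s\,ds .
\end{gather*}
Here $S'=\pa_kS$. Let $\vartheta(t)=\min(1,t/t_0)$ if $t_0>0$, and $\vartheta=1$ if $t_0=0$. In both cases $\vartheta\dot X=0$ at $t=0$. Consider the system
\begin{equation}\label{eq}
\sm(\dot w,\vp)+\nu\sd(w,\vp)+\langle Ah_s\rangle(\vp)+\beta_c\sum_\pm(w^\perp\vp^\perp)(\pm1)=f(\vp)\quad(\vp\in V_1),\qquad\dot h=w^\perp,
\end{equation}
with $u(0)=0$. The source is $f=f(t,u)=-(f_0+\dots+f_4)$, where
\begin{align*}
f_0(\vp)&=\vartheta\nu\,\cD_X(\dot X,B_0\cT\vp),\\
f_1(\vp)&=\int_\Om\big(\na\Phi\,Y_1+\na\dot X(Y+b)\big)\cdot\tilde\vp+\int_\Om\ddot z\,\na\xi\cdot\cT\vp+g\int_I\zeta\,Q_1\vp^\perp\\
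&\qquad+\beta_c\sum_\pm\big(\zeta_1Q\vp^\perp-w^\perp\vp^\perp\big)(\pm1),\\
f_2(\vp)&=\int_\Om(\na\xi_1\cdot Y)\,\tilde\vp_2-\int_\Om BY\cdot(b\cdot\na)\tilde\vp,\\
f_3(\vp)&=\nu\,\cD_\Phi(\dot X+BY,\tilde\vp)-\nu\,\cD_X(\dot X+B_0\cT w,B_0\cT\vp),\\
f_4&=\big\langle S(h_s)-S'(\Pi h_s)h_s\big\rangle .
\end{align*}

\begin{lemma}\label{equiv}
System \eqref{eq} says that the left side of \eqref{weak}, for the pair \eqref{ansatz}, equals $(1-\vartheta)\nu\,\cD_X(\dot X,B_0\cT\vp)$. In particular it is equivalent to \eqref{weak} for $t\ge t_0$.
\end{lemma}

\pf By \eqref{bid}, the pulled-back acceleration multiplied by $J$ is
\[
J\dot U+b\cdot\na U=J\ddot X+\na\dot X\,b+\pa_t(\na\Phi\,Y)+\dv(BY\otimes b).
\]
Here
\begin{gather*}
\pa_t(\na\Phi\,Y)=\na\Phi(\cT\dot w+Y_1)+\na\dot X\,Y+(\na\xi_1\cdot Y)e_2,\\
J\ddot X\cdot\tilde\vp=\ddot X\cdot B_0\cT\vp+\ddot z\,\na\xi\cdot\cT\vp .
\end{gather*}
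Integrate the divergence by parts, using $b\cdot n=0$. Then subtract identity \eqref{weak} for the wave, with the test field $(B_0\cT\vp)\circ X^{-1}$, which has the same flux $Q\vp^\perp$. Since $\eta^\nu_x=(z_s+h_s)/x_s$, the surface terms leave
\[
\langle S(h_s)\rangle(\vp)+g\int_I\zeta\,Q_1\vp^\perp+\beta_c\sum_\pm(\zeta_1Q\vp^\perp)(\pm1).
\]
Collecting the terms gives \eqref{eq}. \ef

\section{A priori estimates and the truncated problem}

Set $\hat Y=Y\min(1,\Lambda\sqrt\nu/|Y|)$. The map $Y\mapsto\hat Y$ is pointwise $1$-Lipschitz. {\it In this section, $Y$ and $b$ are replaced in $f_2$ by $\hat Y$ and $\hat b=\hat Y+\xi_1\rot x$.} The other terms are unchanged.

For a state $u$, define
\[
e(u)=\|w\|+\|h\|_{H^1},\qquad|u|=\lambda^{1/2}e(u)+\nu^{1/2}\|w\|_{H^1}+\nu^{1/4}\|h\|_{H^{3/2}}+|w^\perp|_c+|h_s|_c .
\]
Trajectories and sources are extended by zero to $t<0$. We write $u^\tau(t)=u(t-\tau)$ and $\pa^\tau u=(u-u^\tau)/\tau$. The norms for trajectories are
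\[
\|u\|_0=\|e(u)\|_{L^\infty_\lambda}+\big\||u|\big\|_{L^2_\lambda},\quad\|u\|_1=\sup_{0<\tau<1}\|\pa^\tau u\|_0,\quad\|u\|_2=\big\|\,\|h_s\|_Z+\nu\|w\|_{W^{1,p}}\big\|_{L^\infty_\lambda}.
\]
Integrating in time from $u(0)=0$, one has
\begin{equation}\label{poin}
\|u\|_0\le C\lambda^{-1}\|u\|_1,\qquad\big\||u|\big\|_{L^\infty_\lambda}\le C\lambda^{-1/2}\|u\|_1 .
\end{equation}
For a linear form $f$ on $V_1$, let $|f|_*$ and $|f|_p$ be the least constants such that
\[
|f(\vp)|\le|f|_*\big(\lambda^{1/2}\|\vp\|+\nu^{1/2}\|\vp\|_{H^1}+|\vp^\perp|_c\big),\qquad|f(\vp)|\le|f|_p\|\vp\|_{W^{1,p'}} .
\]
The second inequality is required only when $\vp^\perp\in C_c^\infty(I)$. By Lemma \ref{oneD},
\begin{equation}\label{cap}
|\langle k\rangle|_*\le C\nu^{-1/2}\min\big(\|k\|_{\tilde H^{1/2}},\|k\|_Z\big),\qquad|\langle k\rangle|_p\le C\|k\|_Z .
\end{equation}

We work in the set
\[
\cB=\big\{u\ \big|\ \dot h=w^\perp,\ u(0)=0,\ \|u\|_1+\|u\|_2\le R\eps\big\}.
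\]
It is complete for $\|\cdot\|_0$, by weak lower semicontinuity. Its elements satisfy $\|\dot w\|\le C_*\eps$, and their values lie in a convex set of states of the form
\begin{equation}\label{adm}
e(u)+\|w^\perp\|_{H^1}+\|h_s\|_Z\le C_*\eps,\qquad\|w\|_{H^1}\le C_*\nu^{1/4},\qquad\|w\|_{W^{1,p}}\le C_*\nu^{-1/4}.
\end{equation}
We call such states {\it admissible}. By H\"older's inequality they have $\|w\|_{W^{1,q}}\le C_*$. Therefore
\begin{equation}\label{adm2}
\|\xi\|_{W^{2,p}}+\|\xi_1\|_{W^{1,4}}\le C_*\eps,\qquad\|Y\|_{H^1}+\|b\|_{H^1}\le C_*\nu^{1/4},\qquad\|Y\|_{W^{1,q}}\le C_* .
\end{equation}

\subsection{The linear problem}

Fix $\bar u\in\cB$ and compute $\sm$ and $A$ from $\bar u$. The form $\sm$ is uniformly equivalent to the $L^2$ product on $H$. By \eqref{ops}, \eqref{adm2} and Korn's inequality,
\begin{equation}\label{coef1}
\begin{split}
&|\dot\sm(w,\vp)|\le C\|w\|\|\vp\|+C_*\eps\|w\|\|\vp\|_{H^1},\\
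&\sd(w,w)\ge c\|w\|_{H^1}^2-C\|w\|^2,\qquad|\sd(w,\vp)|+|\dot\sd(w,\vp)|\le C\|w\|_{H^1}\|\vp\|_{H^1}.
\end{split}
\end{equation}
Write $A=A^0+A^1$ with $A^0=S'(0)$. By \eqref{X} and Lemma \ref{oneD}(iv),
\begin{equation}\label{coef2}
A^0\ge c,\quad\|A^0\|_{W^{2,\infty}(0,T;Z)}\le C,\quad\|A^1\|_{L^\infty Z}\le C_*\eps,\quad\|\dot A^1\|_{L^2Z}\le C_*\eps\nu^{-1/8}.
\end{equation}
With these coefficients and a given source, \eqref{eq} is a linear problem. By a {\it solution} we mean one with $u(0)=0$ and
\[
w\in W^{1,\infty}(0,T;H)\cap H^1(0,T;V),\qquad h\in W^{1,\infty}(0,T;H^1),\qquad h_s\in L^\infty(0,T;Z).
\]

\begin{prop}\label{lin}
The following holds if $\lambda$ is larger than a constant $C$.

\noindent{\rm(i)} A solution with source $f+\langle j\rangle$, where $j\in L^\infty(0,T;Z)$ and $j(0)=0$, satisfies $\|u\|_0\le CF$, with
\[
F=\big\||f|_*\big\|_{L^2_\lambda}+\lambda^{-1/2}\|\pa_tj\|_{L^2_\lambda L^2}+\big\|\,\nu^{1/4}\|j\|_{H^{1/2}}+|j|_c\big\|_{L^2_\lambda}.
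\]
{\rm(ii)} Suppose that $[f]:=\sup_\tau\big\||\pa^\tau f|_*\big\|_{L^2_\lambda}+\big\||f|_p\big\|_{L^\infty_\lambda}$ is finite. Then there is a unique solution with source $f$, and $\|u\|_1+\|u\|_2\le C[f]$.
\end{prop}

\pf Step 1: the energy. Taking $\vp=w$ gives
\[
\frac12\frac d{dt}\Big(\sm(w,w)+\int_IAh_s^2\Big)+\nu\sd(w,w)+\beta_c\sum_\pm w^\perp(\pm1)^2=f(w)+\int_Ij\dot h_s+\frac12\dot\sm(w,w)+\frac12\int_I\dot Ah_s^2 .
\]
Multiply by $e^{-2\lambda t}$ and integrate. The last two terms are absorbed by \eqref{coef1} and \eqref{coef2}, because $\eps\nu^{-1/2}$ and $\|\dot A^1\|_{L^1L^\infty}$ are $o(1)$. Integrate the $j$ term by parts in time, and use
\[
\lambda^{1/2}\|j\|_{L^\infty_\lambda L^2}+\lambda\|j\|_{L^2_\lambda L^2}\le C\|\pa_tj\|_{L^2_\lambda L^2}.
\]
This bounds by $CF$ all the terms of $\|u\|_0$, except those with $|h_s|_c$ and $\|h\|_{H^{3/2}}$.

\medskip\noindent Step 2: the slopes at the contact points. Fix $\chi_0\in C_c^\infty(I)$ with integral $1$. For a function $\phi$ on $I$ put $\phi^0=\phi-\chi_0\int\phi$. Let $\phi_n$ be monotone logarithmic cut-offs, which concentrate at $s=1$ and satisfy $\phi_n(1)=1$ and $\|\phi_n\|_{H^{1/2}}\to0$. Take $\vp=\cL\phi_n^0$ and let $n\to\infty$. Since $Ah_s-j$ is continuous, we get
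\[
\big|(Ah_s-j+\beta_cw^\perp)(1)\big|\le|f|_* .
\]
The point $s=-1$ is similar. Thus $\||h_s|_c\|_{L^2_\lambda}\le CF$.

\medskip\noindent Step 3: the gain of half a derivative. Let $\Theta=Ah_s$. For $\phi\in C_c^\infty(I)$, take $\vp=\cL\phi^0$. We obtain
\[
\int_I(\Theta-j)\phi_s=-\frac d{dt}\sm(w,\cL\phi^0)+\mathcal G(\phi),
\]
where
\begin{gather*}
|\sm(w,\cL\phi^0)|\le C\|w\|\|\phi\|_{(H^{1/2})'},\\
|\mathcal G(\phi)|\le C_*\big(e(u)+\nu\|w\|_{H^1}+|f|_*+\|j\|_{L^2}\big)\|\phi\|_{H^{1/2}} .
\end{gather*}
Taking primitives in $s$, we can write $\Theta=\dot\Theta_1+\Theta_2$ with
\[
\|\Theta_1\|_{H^{3/2}}\le C\|w\|,\qquad\|\Theta_2\|_{L^2_\lambda H^{1/2}}\le(C_*+C\nu^{-1/4})F .
\]
On the other hand, $\dot\Theta=Aw^\perp_s+\dot Ah_s$, so
\[
\|\dot\Theta\|_{H^{-1/2}}\le C\|w\|_{H^1}+C\|\dot A\|_{L^\infty}\|h_s\|_{L^2}.
\]
Extend these functions to $\mathbb R$ by the fixed extension operator. Write $\|\Theta\|_{H^{1/2}}^2=(\Theta,\dot\Theta_1+\Theta_2)_{H^{1/2}}$. Integrate the $\dot\Theta_1$ term by parts in time, pairing $H^{-1/2}$ with $H^{3/2}$. With Step 1 this yields
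\[
\|\Theta\|^2_{L^2_\lambda H^{1/2}}\le C\|w\|_{L^2_\lambda H^1}\|w\|_{L^2_\lambda L^2}+(C_*+C\nu^{-1/2})F^2\le C\nu^{-1/2}F^2 .
\]
Since $A^{-1}$ is bounded in $Z$, part (i) follows. So does the uniqueness in (ii).

\medskip\noindent Step 4: existence and spatial regularity. The estimates below depend on $A^1$ only through \eqref{coef2}. We may therefore mollify $A^1$ in time, and pass to a weak limit at the end. Use the Galerkin method in $V_1$. Since $f(0)=0$, the approximations have $\dot w(0)=0$. Differentiate the Galerkin system in time, test with $\dot w$, and integrate $\int\dot Ah_s\ddot h_s$ by parts in time. This gives a solution with $\dot w\in L^\infty H\cap L^2V$ and $\dot h\in L^\infty H^1$.

Now fix $t$. We have $\cT w=w_0+\cL Q_1w^\perp$, where $w_0=w-\cL w^\perp$ is tangent to $\pa\Om$. Test with fields such that $\vp^\perp=0$, and apply Lemma \ref{slip} to $(B_0w_0)\circ X^{-1}$. The wall friction is of lower order, and we get
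\[
\nu\|w\|_{W^{1,p}}\le C\big(|f|_p+\|\dot w\|+\nu\|w^\perp\|_{H^1}+\nu\|w\|_{H^1}\big).
\]
Next test with $\cL\phi$, where $\phi\in C_c^\infty(I)$ has mean zero. By Lemma \ref{oneD}(iii), $\|Ah_s\|_Z$ is bounded by the same right side plus $C\|h_s\|_{L^2}$. Hence $h_s\in L^\infty Z$, and
\begin{equation}\label{ell}
\|u\|_2\le C\big([f]+\|u\|_1\big).
\end{equation}

\noindent Step 5: the time derivative. The quotient $\pa^\tau u$ solves the linear problem with source
\[
\pa^\tau f-(\pa^\tau\sm)(\dot w^\tau,\cdot)-\nu(\pa^\tau\sd)(w^\tau,\cdot)-\big\langle(\pa^\tau A^1)h^\tau_s\big\rangle+\langle j\rangle,\qquad j=-(\pa^\tau A^0)h^\tau_s .
\]
We apply (i). All terms of $F$ are bounded uniformly in $\tau$ by Step 4, so $\|u\|_1<\infty$. By \eqref{poin}, \eqref{coef1} and \eqref{coef2}, the terms with $\pa^\tau\sm$, $\pa^\tau\sd$ and $j$ contribute at most $(C\lambda^{-1}+o(1))\|u\|_1$. By \eqref{cap}, the term with $\pa^\tau A^1$ contributes at most
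\[
C_*\nu^{-1/2}\eps\,\nu^{-1/8}\|u\|_2=o(1)\|u\|_2 .
\]
Together with \eqref{ell}, this proves (ii) for large $\lambda$. \ef

\subsection{Estimates for the source}

\begin{prop}\label{source}
For admissible states $u,u_1,u_2$ and times $t,t_1,t_2\in[0,T]$,
\begin{gather*}
|f(t_1,u_1)-f(t_2,u_2)|_*\le\big(C\Lambda\lambda^{-1/2}+o(1)\big)|u_1-u_2|+C|t_1-t_2|\big(\eps+\Lambda\lambda^{-1/2}|u_2|\big),\\
|f(t,u)|_p\le C|u|+\eps,\qquad f(0,0)=0 .
\end{gather*}
\end{prop}

\pf The admissible set is convex. So it suffices to bound the variation $\delta f_i$ in a direction $\delta u$, and the derivative $\pa_tf_i$ at fixed $u$. We use
\[
\|Y\|+\|Y_1\|+\|b\|+\|\xi_1\|+\|\na\xi\|_{L^4}\le Ce(u),\qquad\|\na\xi_1\|\le C(\|w\|_{H^1}+\|h\|_{H^1}),
\]
which follow from \eqref{ops}. The quantities on the left are linear in $u$. The same bounds hold for their time derivatives at fixed $u$.

\medskip\noindent- Estimate for $f_0$. We can write $\cD_X(\dot X,\psi)=\int_\Om M_1:\na\psi+\int_\Sigma M_2\cdot\psi$. Here $M_1,\dot M_1$ are bounded in $W^{1,p}$, and $M_2,\dot M_2$ are bounded functions. Integrating by parts and using the trace inequality,
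\[
|f_0(\vp)|+|\pa_tf_0(\vp)|\le C\nu\|\vp\|^{1/2}\|\vp\|_{H^1}^{1/2}\le C\eps\big(\|\vp\|+\nu^{1/2}\|\vp\|_{H^1}\big).
\]
Also $|f_0|_p\le C\nu$, and $f_0=0$ at $t=0$. The other $f_i$ vanish when $u=0$.

\medskip\noindent- Estimate for $f_1$. Freeze the matrices $\na\Phi$ and $B$. Then $f_1$ is linear in $u$. Since $Q\vp^\perp-\vp^\perp$ is a constant bounded by $C\|\vp\|$,
\[
|f_1(\vp)|\le C\big(e(u)+|w^\perp|_c\big)\|\vp\|+Ce(u)|\vp^\perp|_c .
\]
Hence $|f_1|_*\le C\lambda^{-1/2}|u|$ and $|f_1|_p\le C|u|$. The bound for $\pa_tf_1$ is the same; it uses $\na\ddot X\in L^\infty$ and $\dddot z\in L^4$. Varying the frozen matrices adds at most
\[
C\|\na\delta\xi\|_{L^4}\,e(u)\,\|\cT\vp\|_{L^4}\le C_*\eps\|\delta h\|_{H^1}\|\vp\|_{H^1}.
\]
The norm $|\cdot|_*$ of this term is $o(1)|\delta u|$.

\medskip\noindent- Estimate for $f_2$. We have $|\hat Y|+|\hat b|\le3\Lambda\sqrt\nu$ and $|\delta\hat Y|\le|\delta Y|$. We vary in turn $\na\xi_1$, the factor $\hat Y$ in the first integral, the product $\hat Y\otimes\hat b$, and $B$. This gives
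\begin{align*}
|\delta f_2(\vp)|\le{}&C\Lambda\sqrt\nu\big(\|\delta w\|_{H^1}+\|\delta h\|_{H^1}\big)\|\vp\|+C_*\eps\,e(\delta u)\|\vp\|_{H^1}\\
&+C\Lambda\sqrt\nu\,e(\delta u)\|\vp\|_{H^1}+C_*\nu\|\delta h\|_{H^{3/2}}\|\vp\|_{H^1}.
\end{align*}
Thus $|\delta f_2|_*\le(C\Lambda\lambda^{-1/2}+o(1))|\delta u|$. In the same way $|\pa_tf_2|_*\le C\Lambda\lambda^{-1/2}|u|$. Finally $|f_2|_p\le C_*\nu$.

\medskip\noindent- Estimate for $f_3$. Regard $\cD_\Phi(U,B\psi)$ as a function of the matrix $M=\na\Phi$. By the H\"older and Sobolev inequalities, its variation in $M$ is bounded by
\[
C\min\big(\|\delta M\|_{W^{1,q}}\|U\|_{H^1},\ \|\delta M\|_{H^1}\|U\|_{W^{1,q}}\big)\|\psi\|_{H^1}.
\]
Also $\|(\delta B)Y\|_{H^1}\le C\|\delta M\|_{H^1}\|Y\|_{W^{1,q}}$. Since $f_3$ vanishes when $h=0$, \eqref{adm2} gives
\[
|\delta f_3(\vp)|\le C_*\nu\big(\eps\|\delta w\|_{H^1}+\|\delta h\|_{H^{3/2}}\big)\|\vp\|_{H^1},\qquad|\pa_tf_3(\vp)|\le C_*\nu\eps\|\vp\|_{H^1}.
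\]
So $|\delta f_3|_*\le C_*\nu^{1/4}|\delta u|$ and $|\pa_tf_3|_*\le o(1)\eps$. Pairing $W^{1,p}$ with $W^{1,p'}$, we get $|f_3|_p\le C_*\nu\eps(1+\|w\|_{W^{1,p}})\le o(1)\eps$.

\medskip\noindent- Estimate for $f_4$. With $k=h_s$, we have $\delta f_4=\langle k_1-k_2\rangle$, where
\[
k_1=\big(S'(k)-S'(\Pi k)\big)\delta k,\qquad k_2=S''(\Pi k)\,k\,\Pi\delta k .
\]
The factor $S'(k)-S'(\Pi k)$ vanishes at $s=\pm1$. Its norm in $Z_0$ is at most $C_*\eps\nu^{\varkappa/8}$. By Lemma \ref{oneD}(i) and \eqref{cap},
\[
|\langle k_1\rangle|_*\le C_*\nu^{-1/2}\eps\,\nu^{\varkappa/8}\|\delta h\|_{H^{3/2}}\le C_*\nu^{\varkappa/8}|\delta u| .
\]
This is the critical term, and it is the reason for introducing $\Pi$. By Lemma \ref{oneD}(iv),
\[
|\langle k_2\rangle|_*\le C_*\nu^{-1/2}\eps\,\nu^{-1/8}\big(\|\delta k\|_{L^2}+|\delta k|_c\big)\le C_*\nu^{1/8}|\delta u| .
\]
Finally, $S(k)-S'(\Pi k)k$ and its time derivative at fixed $k$ vanish to second order at $k=0$. Their norms in $Z$ are therefore at most $C_*\eps^2$. So $|\pa_tf_4|_*+|f_4|_p\le o(1)\eps$. \ef

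\subsection{The fixed point}

\begin{prop}\label{fix}
For every $\Lambda\ge1$ there are $R$ and $\lambda$ such that, for small $\nu$, the truncated system \eqref{eq} has a unique solution in $\cB$.
\end{prop}

\pf For $\bar u\in\cB$, let $u$ solve the linear problem with the coefficients of $\bar u$ and the source $f(t,\bar u(t))$. By Propositions \ref{lin}(ii) and \ref{source}, and by \eqref{poin},
\[
\|u\|_1+\|u\|_2\le C_0\eps+\big(C\Lambda\lambda^{-1/2}+o(1)\big)R\eps .
\]
Take $R=2C_0$, with $C_0\ge1$. Then take $\lambda$ large, and then $\nu$ small. It follows that $u\in\cB$.

Let $u_1,u_2$ be the images of $\bar u_1,\bar u_2$, and let $\delta$ now denote a difference. Then $\delta u$ solves the linear problem with the coefficients of $\bar u_1$ and the source
\[
\delta f-(\delta\sm)(\dot w_2,\cdot)-\big\langle(\delta A)\,\pa_sh_2\big\rangle .
\]
We have
\[
|(\delta\sm)(\dot w_2,\vp)|\le C_*\eps\|\delta\bar h\|_{H^1}\|\vp\|_{H^1},\qquad\|(\delta A)\,\pa_sh_2\|_Z\le C_*\eps\nu^{-1/8}|\delta\bar u| .
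\]
Propositions \ref{lin}(i) and \ref{source} give $\|\delta u\|_0\le(C\Lambda\lambda^{-1/2}+o(1))\|\delta\bar u\|_0$. For $\lambda$ large and $\nu$ small, the map is a contraction. \ef

\section{Vorticity estimates and the inviscid limit}

Let $u$ be the solution given by Proposition \ref{fix}. In this section we suppose that
\begin{equation}\label{boot}
\|Y(t)\|_{L^\infty}\le\Lambda\sqrt\nu\qquad\hbox{for }t\in[0,T_1].
\end{equation}
The truncation is then inactive on $[0,T_1]$, and Lemma \ref{equiv} applies there. Our aim is to improve \eqref{boot} to a bound that does not depend on $\Lambda$.

\subsection{The equation for the vorticity}

Let $\varpi=(\curl v^\nu)\circ\Phi$ and $G=J(\na\Phi)^{-1}(\na\Phi)^{-T}$. Let $G_0$ be the same matrix for $X$. Since $v$ is irrotational,
\begin{equation}\label{vort}
J\varpi=\curl\big((\na\Phi)^TU\big)=\curl\big(\dot z\,\na\xi+G^{-1}Y\big).
\end{equation}
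The bound on $\|u\|_1$ gives $\|\dot\xi\|_{L^2H^2}\le C_*\nu^{1/2}$ and $\|\dot Y\|_{L^2H^1}\le C_*\nu^{1/4}$. With \eqref{adm2} we deduce
\begin{equation}\label{vt}
\|\pa_t(J\varpi)\|_{L^2L^2}\le C_*\nu^{1/4},\qquad\varpi(0)=0 .
\end{equation}

\begin{lemma}\label{veq}
For almost every $t\in[0,T_1]$ and all $\theta\in H^2\cap H^1_0(\Om)$,
\[
\int_\Om\Big(\pa_t(J\varpi)\theta-\varpi\,b\cdot\na\theta-\nu\varpi\dv(G\na\theta)\Big)=-\nu\int_{\pa\Om}k\,G\na\theta\cdot n+\nu\,\mathcal E(\theta).
\]
Here $\|k\|_{L^\infty}\le C_1$, and $|\mathcal E(\theta)|\le C_*\big(\eps\|\na\theta\|_{L^2(\pa\Om)}+\nu\|\theta\|_{H^2}\big)$.
\end{lemma}

\pf Take $\vp=\rot\theta$ in Lemma \ref{equiv}. Then $\vp^\perp=0$ and $\cT\vp=\vp$, and the test field is $\rot(\theta\circ\Phi^{-1})$. The acceleration gives the first two terms on the left. For smooth $\Phi$ and $U$ this is the identity
\[
\curl(\pa_tv^\nu+v^\nu\cdot\na v^\nu)=\pa_t\curl v^\nu+\dv(v^\nu\curl v^\nu),
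\]
and the general case follows by density. By \eqref{curlid},
\[
\cD_\Phi(U,B\vp)=-\int_\Om\varpi\dv(G\na\theta)+2\cN(U,B\vp)+\alpha\int_\Sigma U\cdot B\vp\,|\na\Phi\,\tau_b| .
\]
The same formula holds for $\cD_X(\dot X,B_0\vp)$, with zero vorticity.

On $\pa\Om$, the field $\vp$ is a bounded multiple of $G\na\theta\cdot n$. Moreover $|U|\le C$ and $|b|\le1$, by \eqref{boot}. So the wall friction terms contribute a bounded amount to $k$. Split $U=\dot X+\xi_1e_2+Bb$ as in \eqref{bid}.

\medskip\noindent- Since $\dot X\in C^1$, \eqref{N1} shows that $\cN(\dot X,B\vp)$ and $\cN(\dot X,B_0\vp)$ contribute a bounded amount to $k$.

\noindent- The first component of $B\vp$ vanishes on the part of $\Sigma$ where $\xi_1\ne0$. By \eqref{N1} and density,
\[
|\cN(\xi_1e_2,B\vp)|\le C\|\pa_s\zeta_1\|_{L^2(I)}\|\na\theta\|_{L^2(\G)}\le C_*\eps\|\na\theta\|_{L^2(\G)}.
\]
This term goes into $\mathcal E$.

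\noindent- By \eqref{adm2}, the difference $\cN(Bb,B\vp)-\cN(B_0b,B_0\vp)$ is at most
\[
C\|\xi\|_{W^{2,p}}\|b\|_{H^1}\|\theta\|_{H^2}\le C_*\nu\|\theta\|_{H^2}.
\]
It also goes into $\mathcal E$.

\noindent- After the change of variables $X$, the fields $B_0b$ and $B_0\vp$ are tangent to $\pa\Om_t$. By \eqref{N2}, the term $\cN(B_0b,B_0\vp)$ contributes a bounded amount to $k$. \ef

\subsection{Comparison by duality}

\begin{lemma}\label{comp}
Let $W\ge0$ be Lipschitz in $t$ with values in $L^\infty(\Om)$, and bounded in $t$ with values in $W^{2,p}(\Om)$. Suppose that $W\ge C_1$ on $\pa\Om$, and that
\[
J\dot W+b\cdot\na W-\nu\dv(G\na W)\ge0\qquad\hbox{in }(0,T_1)\times\Om .
\]
Then $\|(|\varpi|-W)_+\|_{L^2((0,T_1)\times\Om)}\le C_*\nu$.
\end{lemma}

\pf For $F\in L^2((0,T_1)\times\Om)$ with $F\ge0$, consider the backward problem
\[
-J\dot\theta-b\cdot\na\theta-\nu\dv(G\na\theta)=F,\qquad\theta|_{\pa\Om}=0,\qquad\theta(T_1)=0 .
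\]
The matrix $G$ is continuous in time with values in $W^{1,q}$, and it is close to $G_0$. By \eqref{Dir}, $\dv(G\na\cdot)$ is an isomorphism from $H^2\cap H^1_0$ onto $L^2$, with uniform bounds. Freezing the coefficients on short time intervals gives a solution $\theta\in H^1(0,T_1;L^2)\cap L^2(0,T_1;H^2)$. Testing with the negative part of $\theta$ and using \eqref{bid}, we find $\theta\ge0$. Hence $G\na\theta\cdot n\le0$ on $\pa\Om$.

Multiply the equation by $-\dot\theta$. Since $|b|\le C_*\sqrt\nu$,
\[
c\|\dot\theta\|^2-\frac\nu2\frac d{dt}\int G\na\theta\cdot\na\theta\le C\|F\|^2+C_*\nu\|\na\theta\|^2+C_*\nu\eps\|\na\theta\|\|\theta\|_{H^2}.
\]
Here we used that $\dot G$ is a bounded function plus a term of size $C_*\eps$ in $L^4$. The equation also gives
\[
\nu\|\theta\|_{H^2}\le C\big(\|\dot\theta\|+\|F\|\big)+C_*\sqrt\nu\|\na\theta\| .
\]
By Gronwall's lemma,
\[
\sqrt\nu\|\na\theta\|_{L^\infty L^2}+\nu\|\theta\|_{L^2H^2}\le C_*\|F\|_{L^2L^2}.
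\]
The trace inequality then gives $\|\na\theta\|_{L^2L^2(\pa\Om)}\le C_*\nu^{-3/4}\|F\|_{L^2L^2}$. Therefore $\int_0^{T_1}|\mathcal E(\theta)|\,dt\le C_*\|F\|_{L^2L^2}$.

Use $\theta$ in Lemma \ref{veq} and integrate in time. We obtain
\[
\Big|\iint\varpi F\Big|\le\nu\int_0^{T_1}\!\!\int_{\pa\Om}C_1(-G\na\theta\cdot n)+C_*\nu\|F\|_{L^2L^2}\le\iint WF+C_*\nu\|F\|_{L^2L^2}.
\]
The last inequality is Green's formula for $W$, together with $\theta\ge0$. Now choose $F=(\pm\varpi-W)_+$. \ef

\begin{prop}\label{Linf}
Under \eqref{boot}, one has $\|Y(t)\|_{L^\infty}\le C_4\sqrt\nu$ on $[0,T_1]$. The constant $C_4$ does not depend on $\Lambda,\lambda,R$ or $T_1$.
\end{prop}

\pf Step 1: a barrier. Put $y(t)=\nu^{-1/2}\|Y(t)\|_{L^\infty}$ and $D^\nu_t=\pa_t+v^\nu\cdot\na$. We have $|\xi|\le\sqrt\nu$. Comparing the points $\Phi$ and $X$ and using \eqref{dist}, we find in $\Om^\nu_t$
\[
d_i\ge-\sqrt\nu,\qquad|D^\nu_td_i|\le C\big(|d_i|+\sqrt\nu(1+y)\big).
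\]
Define
\[
\rho(t)=\sqrt\nu\,e^{C_2t},\qquad\mu(t)=1+C_3\int_0^t(1+y),\qquad W_i=e^{\mu-d_i/\rho}.
\]
Then
\[
W_i^{-1}(D^\nu_t-\nu\Delta)W_i=\dot\mu+\frac{C_2d_i-D^\nu_td_i}\rho-\frac{\nu|\na d_i|^2}{\rho^2}+\frac{\nu\Delta d_i}\rho .
\]
This is nonnegative if we choose first $C_2$ and then $C_3$ large. Moreover $W_1\ge1$ on $\G^\nu_t$, and $W_2\ge1$ on $\G_b$. So Lemma \ref{comp} applies to $W=C_1(W_1+W_2)\circ\Phi$. It also applies to the constant $W=C_1$.

Fix $t_1\le T_1$, and let $d=\dist(\cdot,\pa\Om)$. For $t\le t_1$, the smaller of these two barriers is at most
\[
C\min\big(1,e^{\mu(t_1)-cd/\sqrt\nu}\big)\le Ce^{-d/\ell},\qquad\ell=c^{-1}\sqrt\nu\,\mu(t_1).
\]
Note that $\ell\le C_*\sqrt\nu$ is small. For a suitable $C$, the function $\mathsf e=(|J\varpi|-Ce^{-d/\ell})_+$ thus satisfies $\|\mathsf e\|_{L^2((0,t_1)\times\Om)}\le C_*\nu$. The envelope $e^{-d/\ell}$ does not depend on $t$, so \eqref{vt} gives
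\begin{equation}\label{ebound}
\|\mathsf e(t_1)\|^2\le2\|\mathsf e\|_{L^2L^2}\|\pa_t(J\varpi)\|_{L^2L^2}\le C_*\nu^{5/4}.
\end{equation}

\noindent Step 2: the velocity at time $t_1$. Write $w-\cL w^\perp=\rot\theta$ with $\theta\in W^{2,p}\cap H^1_0(\Om)$. Then
\[
Y-\rot\theta=\cL Q_1w^\perp+\cK h,
\]
which is bounded by $C_*\eps$ in $W^{1,p}$. By \eqref{vort} and \eqref{adm2}, the function
\[
-\dv(G_0\na\theta)=\curl(G_0^{-1}\rot\theta)
\]
differs from $J\varpi$ by at most $C_*\eps$ in $L^2$. By \eqref{ebound}, it can therefore be written as $\varpi_1+\varpi_2$, with
\[
|\varpi_1|\le Ce^{-d/\ell},\qquad\|\varpi_2\|\le C_*\nu^{5/8}.
\]
We also have $\|\varpi_2\|_{L^q}\le C_*$, since $\|w\|_{W^{1,q}}\le C_*$. By interpolation, $\|\varpi_2\|_{L^r}\le C_*\nu^{9/16}$ for some fixed $r>2$.

The change of variables $X$ turns $\dv(G_0\na\cdot)$ into the Laplacian on $\Om_{t_1}$. Apply Lemma \ref{layer} to the part of $\theta$ generated by $\varpi_1$. Apply \eqref{Dir} and $W^{1,r}\subset L^\infty$ to the part generated by $\varpi_2$. This gives
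\[
\|Y(t_1)\|_{L^\infty}\le C\sqrt\nu\,\mu(t_1)+C_*\nu^{9/16}.
\]
For small $\nu$ it follows that $y(t_1)\le C(1+\int_0^{t_1}y)$ for every $t_1\le T_1$. The constant does not depend on $\Lambda,\lambda,R$. Gronwall's lemma ends the proof. \ef

\subsection{Proof of Theorem \ref{main}}

Choose $\Lambda=2C_4+1$. Then choose $R$ and $\lambda$ as in Proposition \ref{fix}, and finally take $\nu$ small. From now on the constants $C_*$ are fixed.

The field $Y$ is continuous in time in $H^1$ and bounded in $W^{1,p}$. Hence it is continuous in $L^\infty$, and $Y(0)=0$. So \eqref{boot} holds on some interval, and Proposition \ref{Linf} improves it strictly on every such interval. By continuity, \eqref{boot} holds on $[0,T]$. The truncation is therefore never active.

By Lemmas \ref{kin} and \ref{equiv}, the pair \eqref{ansatz} satisfies the kinematic condition and \eqref{weak} on $[t_0,T]$. It has the regularity of a strong solution by \eqref{adm} and \eqref{adm2}, since $\dot w\in L^\infty L^2$.

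It remains to read off the estimates. The difference $\eta^\nu-\eta$ is $\zeta$ composed with the inverse of $s\mapsto x(t,s)$. It is $O(\eps)$ in $W^{2-1/p,p}(I)\subset C^1(\bar I)$, and this also bounds the difference of the angles. At a point $\Phi$ of $\Om^\nu_t\cap\Om_t$,
\[
(v^\nu-v)\circ\Phi=BY+v\circ X-v\circ\Phi=BY+O(\eps),
\]
because $v$ is Lipschitz. We have $\|Y\|\le C\eps$ and $\|Y\|_{L^\infty}\le C\sqrt\nu$, which gives both bounds for $v^\nu-v$. The bound for the vorticity follows from \eqref{vort} and \eqref{adm2}. Finally $u(0)=0$, so the initial data agree when $t_0=0$. \ef

\end{document}
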